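\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bn}{{\bar n}}
\newcommand{\pa}{\partial}

\title{Almost global existence for semilinear Hamiltonian PDEs\\ on arbitrary bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish an abstract almost global existence theorem which applies to boundary value problems. Its main consequence concerns the nonlinear Klein--Gordon equation with Dirichlet conditions on any bounded open subset of $\R^d$, in any dimension. For almost every mass, smooth compactly supported data of size $\eps$ give solutions which exist and remain of size $\eps$ up to times $\eps^{-r}$, with $r$ arbitrary. If the boundary is smooth, all sufficiently regular data satisfying the usual compatibility conditions are allowed. No parity, sign or growth condition is imposed on the nonlinearity. We also treat clamped plates, and the ground state of NLS with Neumann conditions. The proof uses only a weak nonresonance condition, and it replaces the localization of products of eigenfunctions, which fails in the presence of a boundary, by regularity in time.
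\end{abstract}

\tableofcontents

\section{Introduction}

On a bounded region dispersion produces no decay, and the lifespan of a small solution of a nonlinear wave equation depends on the resonances among its linear modes. One speaks of almost global existence when, for every $r$, sufficiently smooth data of size $\eps\ll1$ give solutions which stay smooth and small for $|t|\le\eps^{-r}$.

For semilinear Hamiltonian equations this was first proved in one space dimension \cite{Bou96,Bam03,BG06}, and then on Zoll manifolds \cite{BDGS}. Those works need small divisor estimates which are uniform in the two largest indexes. In higher dimension one usually has only
\begin{equation}\label{weak}
|\omega_{j_1}\pm\dots\pm\omega_{j_q}|\ge\gamma\,\big(\max_i\omega_{j_i}\big)^{-\tau}.
\end{equation}
Condition \eqref{weak} was shown to be sufficient for the Klein--Gordon equation on the torus by Bernier, Faou and Gr\'ebert \cite{BFG}, with a loss of smoothness (see \cite{FM} for longer times). Bambusi, Feola and Montalto \cite{BFM} showed that it is sufficient, with no loss, for Schr\"odinger and beam equations on all flat tori, and this was extended to manifolds with globally integrable geodesic flow in \cite{BFLM}. The most general result known to us is due to Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. It covers, with loss, the Klein--Gordon equation on every compact manifold \emph{without boundary}.

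In these works either there is no boundary, or it is removed by a parity assumption. Without such an assumption, Bernier and Gr\'ebert \cite{BeG} control the low actions of the Klein--Gordon equation on an interval. They work in the energy space, and so depend on the fact that the energy controls the local theory. When it does, small solutions are global; see \cite{BLP} for the critical case in three dimensional domains. For supercritical nonlinearities in a general domain, almost global existence was, to our knowledge, an open problem.

The obstacle is already visible on $(0,\pi)$, where for odd $j$
\begin{equation}\label{slow}
\int_0^\pi\sin^2(x)\sin(jx)\,dx=-\frac{4}{j(j^2-4)}\,.
\end{equation}
The normal forms in high regularity quoted above rest on the fact that the modes with frequency above $N$ have size $N^{-s}$, with $s$ as large as needed. By \eqref{slow}, a quadratic term immediately creates a tail with a \emph{fixed} rate of decay, however smooth the solution is. This tail cannot be neglected, and the nonlinearity does not act on the high order spaces defined by the linear operator.

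\medskip
In this paper we solve the problem by means of an abstract result, Theorem \ref{main}. As in \cite{BFM}, under \eqref{weak}, only the low modes are put in Birkhoff normal form, while the high modes are viewed as solutions of a linear time dependent system, to be controlled through a block structure. In \cite{BFM} the blocks are Bourgain's clusters. On a general domain we use only two blocks, the positive and the negative high frequencies, as in \cite{BFG,BBGI}.

Two further steps are needed to deal with the boundary. First, we construct an approximately invariant manifold, parametrized by the low modes, which contains the whole tail \eqref{slow}. It is the \emph{distance from this manifold} which plays the role of the high modes. Second, we measure regularity by time derivatives, which commute with the boundary conditions. We show that a solution with many bounded time derivatives is automatically very close to the manifold. The block structure then keeps the distance small in $L^2$, its time derivatives grow at most polynomially, and elliptic estimates convert this into pointwise bounds. All that is required of the linear operator is a Weyl upper bound, condition \eqref{weak}, and a smoothing property of the resolvent.

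Several of the tools are classical. Differentiation in time is the standard approach to mixed hyperbolic problems \cite{Ika}. The manifold is built by the parametrization method \cite{CFL}, the projector on the positive frequencies as in adiabatic theory \cite{Nen}, and the approximate actions as loop integrals, following Kruskal \cite{Kru}. Polynomial bounds for linear time dependent equations can be found in \cite{MR}. The nonresonance condition in terms of blocks is of the type used in \cite{DS,BFLM,BBGI}.

\medskip
We give three applications: (1) the Klein--Gordon equation, for almost every mass, on any bounded open set and on any compact manifold with smooth boundary; (2) clamped plates with first order derivatives in the Hamiltonian; (3) the constant ground state of defocusing NLS in a Lipschitz domain with Neumann conditions.

Finally we point out two limitations. As in \cite{BFG,BBGI}, and unlike \cite{BFM}, the norm which stays small is weaker than the norm in which the datum is small. Moreover a parameter is needed to obtain \eqref{weak}, so the massless wave equation is not covered.

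\section{The abstract theorem}

\subsection{Phase space}

Let $\cH$ be a real Hilbert space with norm $\|\cdot\|$. Complexifications are denoted by the same symbols. Let $L$ be a skew-adjoint operator admitting an orthonormal basis $e_j^\sigma$, $j\ge1$, $\sigma=\pm1$, with
\[
Le_j^\sigma=-\ii\sigma\omega_je_j^\sigma\,,\qquad e_j^{-}=\overline{e_j^{+}}\,,\qquad 0<\omega_1\le\omega_2\le\dots
\]
Define the real operator $J$ by $Je_j^\sigma=-\ii\sigma e_j^\sigma$. The symplectic form is $\langle JU,U'\rangle$, and $JL$ is selfadjoint.

\begin{hypothesis}\label{H1}
There are Banach spaces $\cH=X_0\supset X_1\supset\dots\supset X_\ell=:X$, with continuous inclusions, such that $L^{-1}:X_i\to X_{i+1}$ is bounded for $0\le i<\ell$.
\end{hypothesis}

We set $\cY:=\{U\in X\cap D(L):LU\in X\}$, with norm $\|U\|_X+\|LU\|_X$. Since $e_j^\sigma=(-\ii\sigma\omega_j)^\ell L^{-\ell}e_j^\sigma$, one has
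\begin{equation}\label{eig}
\|e_j^\sigma\|_\cY\lesssim(1+\omega_j)^{\ell+1}\,.
\end{equation}
For an interval $I$ and $n\ge\ell$ we put $\cC^n(I):=\bigcap_{i=0}^\ell C^{n-i}(I;X_i)$ and
\begin{equation}\label{norm}
|U|_n(t):=\sum_{i=0}^\ell\sum_{k=0}^{n-i}\|\pa_t^kU(t)\|_{X_i}\,.
\end{equation}
We also fix $n_0:=2\ell+2$.

\subsection{The class of perturbations and of data}

We study the Cauchy problem
\begin{equation}\label{eq}
\dot U=LU+F(U)\,,\qquad U(0)=U_0\,.
\end{equation}

\begin{hypothesis}\label{H2}
There is an open ball $B\subset X$ centered at the origin such that:
\begin{itemize}
\item[P.1] $F\in C^\infty(B;X)$, $F(0)=0$ and $dF(0)=0$.
\item[P.2] $dF(U)$ is the restriction to $X$ of an operator $W(U)$ which is bounded on every $X_i$. The maps $W:B\to\cL(X_i)$ are smooth, and each of their derivatives is bounded on $B$.
\item[P.3] \emph{(Hamiltonian structure)} $JW(U)$ is selfadjoint on $\cH$.
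\end{itemize}
\end{hypothesis}

We do not ask $F$ to preserve the domains of the powers of $L$. Accordingly, the condition on the data is nonlinear.

\begin{definition}\label{comp}
A datum $U_0\in B$ is \emph{compatible of order $s$} if there are $U_1,\dots,U_s\in X$ such that, for $0\le k<s$,
\[
U_k\in D(L)\,,\qquad U_{k+1}=LU_k+\pa_t^k\Big|_{t=0}F\Big(\sum_{i\le k}\frac{t^i}{i!}U_i\Big)\,.
\]
Its size is $\|U_0\|_{(s)}:=\sum_{k\le s}\|U_k\|_X$.
\end{definition}

\subsection{Statement of the main result}

\begin{hypothesis}\label{H3}
The indexes are partitioned into finite, possibly empty, blocks $\cB_0,\cB_1,\dots$ with the following properties.
\begin{itemize}
\item[F.1] There are $\beta,\kappa>0$ such that $\omega_j\simeq2^{\beta a}$ for $j\in\cB_a$, and $\#\cB_a\lesssim2^{\kappa a}$.
\item[F.2] Call a multi-index $(j_i,\sigma_i)_{i\le q}$ \emph{unbalanced} if $\sum_{j_i\in\cB_a}\sigma_i\ne0$ for some $a$. For every $q$ there are $\gamma,\tau>0$ such that all unbalanced multi-indexes of length $q$ satisfy
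\[
\Big|\sum_{i=1}^q\sigma_i\omega_{j_i}\Big|\ge\gamma\,\big(1+\max_i\omega_{j_i}\big)^{-\tau}.
\]
\end{itemize}
\end{hypothesis}

We denote by $\Pi_a$ the orthogonal projector on the span of the $e_j^\pm$ with $j\in\cB_a$.

\begin{theorem}\label{main}
Assume Hypotheses \ref{H1}, \ref{H2} and \ref{H3}. Given integers $r,n\ge1$, there is $s_{r,n}$ such that for each $s\ge s_{r,n}$ one can find $\eps_0,C>0$ with the following property. If $U_0$ is compatible of order $s$ and $\|U_0\|_{(s)}\le\eps\le\eps_0$, then \eqref{eq} has a unique solution $U\in\cC^s([-\eps^{-r},\eps^{-r}])$ with values in $B$. For $|t|\le\eps^{-r}$ it satisfies
\begin{align}
\sum_{k\le n}\|\pa_t^kU(t)\|_X&\le C\eps\,,\label{bound}\\
\sum_{a\ge0}\Big|\|\Pi_aU(t)\|^2-\|\Pi_aU_0\|^2\Big|&\le C\eps^{5/2}\,.\label{actions}
\end{align}
\end{theorem}

The proof is based on the normal form constructed in the next section. The local theory for \eqref{eq} is given in Appendix \ref{app}.

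\section{Normal form}\label{NF}

Fix an integer $q\ge2$ and a large integer $a_*$, and set $N:=2^{\beta a_*}$. An index is \emph{low} if it belongs to a block with $a\le a_*$, and \emph{high} otherwise. Let $\Pi:=\sum_{a\le a_*}\Pi_a$ and $E:=\Pi\cH$, endowed with the norm of $\cH$. Let $\Pi_\pm$ be the orthogonal projectors on the closed spans $\cH_\pm$ of the $e_j^\pm$ with $j$ high.

We write $x\preceq y$ for $x\le C'N^Cy$, where \emph{the exponent $C$ depends only on the system, on $q$ and on $n$}. The constant $C'$ may also depend on $s$ and on the number of derivatives taken, but not on $N$ or $\eps$. By F.1 and \eqref{eig},
\begin{equation}\label{low}
\dim E\preceq1\,,\qquad\|\Pi U\|_\cY\preceq\|U\|\,.
\end{equation}

\begin{definition}
Let $\varrho=N^{-C}$. A smooth map $\Phi$ from $\{z\in E:\|z\|<\varrho\}$ to a Banach space is \emph{regular of order $p$} if $\|d^k\Phi\|\preceq\varrho^{-k}$ for all $k\ge0$, and $d^k\Phi(0)=0$ for $k<p$.
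\end{definition}

\begin{remark}\label{curves}
Let $\Phi$ be regular of order $p\le q+1$. Let $z(t)$ be a curve in its domain with $\|\pa_t^lz\|\lesssim\eta\le\varrho$ for $l\le k$. Then
\[
\|\pa_t^k\Phi(z(t))\|\preceq\eta^p\,.
\]
Indeed, by Taylor's formula the terms of the chain rule containing $d^i\Phi$ are $\preceq(\eta/\varrho)^{\max(i,p)}\le(\eta/\varrho)^p$. It will be important that the exponent of $N$ does not depend on $k$.
\end{remark}

\begin{theorem}\label{NFT}
There are $\varrho=N^{-C}$, real polynomials $K:E\to\cY$ and $g:E\to E$, and complex operators $P(z)\in\cL(\cH)$, such that the following holds for $\|z\|<\varrho$.
\begin{itemize}
\item[(i)] $K(z)\in B$. The maps $K(z)-z$ and $g(z)-Lz$ are regular of order $2$, and
\begin{equation}\label{R}
R(z):=LK(z)+F(K(z))-dK(z)g(z)\in X
\end{equation}
is regular of order $q+1$.
\item[(ii)] $\Pi K$ is a diffeomorphism onto a set containing the ball of radius $\varrho/2$. Each derivative of $\varrho^{-1}(\Pi K)^{-1}(\varrho\,\cdot)$ is bounded uniformly in $N$, and $(\Pi dK)^{-1}$ is regular of order $0$.
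\item[(iii)] $g$ commutes with the rotations $e^{\theta J\Pi_a}$, $a\le a_*$, $\theta\in\R$.
\item[(iv)] $P(z)-\Pi_+$ is regular of order $1$, $P(z)$ preserves $D(L)$, and
\[
P(z)\,dK(z)=0\,.
\]
If $M(z):=L+W(K(z))$, then
\begin{equation}\label{cR}
\cR(z):=dP(z)g(z)-[M(z),P(z)]
\end{equation}
extends to a bounded operator on $\cH$, and it is regular of order $q$.
\end{itemize}
\end{theorem}

Thus the image of $K$ is approximately invariant, and the dynamics on it is given by $g$, which is in normal form. The operator $P$ selects an approximately invariant bundle of positive high frequencies for the linearized equation. We prove the theorem in the next two subsections.

\subsection{Homological equations}

Write $z=\sum z_j^\sigma e_j^\sigma\in E$, and put $\mathcal D_0\Phi(z):=d\Phi(z)Lz$. On the monomial $z^{\bf j}=\prod_iz_{j_i}^{\sigma_i}$ the operator $\mathcal D_0$ acts as multiplication by $-\ii\nu$, where $\nu:=\sum_i\sigma_i\omega_{j_i}$. In this subsection $\nu$ comes from a monomial of degree at most $q$, so that $|\nu|\lesssim N$.

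\begin{lemma}\label{hom1}
If $G\in X$ and $\Pi G=0$, the equation $(L+\ii\nu)U=G$ has a unique solution with $\Pi U=0$, and $\|U\|_\cY\preceq\|G\|_X$.
\end{lemma}
\begin{proof}
Let $j$ be high. If $\omega_j\ge2|\nu|+1$, then $|\sigma\omega_j-\nu|\ge1$. Otherwise $\omega_j\lesssim N$. The multi-index obtained by adding $(j,-\sigma)$ to $\bf j$ has exactly one high index, so it is unbalanced, and F.2 gives $|\sigma\omega_j-\nu|^{-1}\preceq1$. Hence $\|U\|\preceq\|G\|$.

From $U=L^{-1}(G-\ii\nu U)$ we get $\|U\|_{X_{i+1}}\lesssim\|G\|_X+N\|U\|_{X_i}$. After $\ell$ steps, $\|U\|_X\preceq\|G\|_X$. Finally $LU=G-\ii\nu U$.
\end{proof}

\begin{lemma}\label{hom2}
If $G\in\cL(\cH_+,\cH)$ and $\Pi_+G=0$, there is $T\in\cL(\cH_+,\cH)$, mapping $D(L)\cap\cH_+$ into $D(L)$, such that
\[
\Pi_+T=0\,,\qquad-\ii\nu T-LT+TL=G\,,\qquad\|T\|\preceq\|G\|\,.
\]
\end{lemma}
\begin{proof}
For the matrix element in the row $e_k^\sigma$ and in the column $e_j^+$, the divisor is $\ii(\sigma\omega_k-\omega_j-\nu)$. Here $j$ is high, and either $k$ is low, or $k$ is high and $\sigma=-1$. The signs of the high indexes in the divisor add up to $-1$ or $-2$, so the multi-index is unbalanced. If $\omega_j+\omega_k$ exceeds a large multiple of $N$, the divisor has modulus at least $1$. Otherwise we apply F.2. So all the divisors have modulus at least some $\eta$ with $\eta^{-1}\preceq1$.

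We now use the formula of \cite{BDM}. Take a smooth function equal to $1/(\ii x)$ for $|x|\ge1$. It belongs to $H^1(\R)$, so it is the Fourier transform of an integrable function. By scaling we get $\phi$ with $\|\phi\|_{L^1}\lesssim\eta^{-1}$ and $\int\phi(t)e^{\ii tx}dt=1/(\ii x)$ for $|x|\ge\eta$. Then
\[
T:=\int_\R\phi(t)\,e^{-\ii\nu t}e^{-tL}Ge^{tL}\,dt
\]
satisfies the bound and solves the equation on each $e_j^+$. Since $L$ is closed, it solves it on $D(L)\cap\cH_+$.
\end{proof}

\subsection{Proof of the normal form theorem}

By \eqref{low}, a polynomial of bounded degree on $E$ has norm $\preceq1$ if and only if its coefficients are $\preceq1$. All the polynomials below have this property, by induction on the degree.

\medskip\noindent\emph{Step 1: the manifold.}
We look for $K=z+\sum_{k=2}^qK_k$ and $g=Lz+\sum_{k=2}^qg_k$, with $K_k,g_k$ homogeneous of degree $k$. The term of degree $k$ in \eqref{R} vanishes if
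\[
\mathcal D_0K_k-LK_k+g_k=G_k\,,
\]
where $G_k$ is an $X$-valued polynomial determined by the terms of lower degree. We solve this equation monomial by monomial. The high component of $K_k$ is given by Lemma \ref{hom1}. Along a low vector $e_j^\sigma$ the divisor is $\ii(\sigma\omega_j-\nu)$. If $({\bf j},(j,-\sigma))$ is unbalanced, we divide by it, using F.2, and put the result in $K_k$. Otherwise we put the term in $g_k$.

This rule commutes with complex conjugation, so $K$ and $g$ are real. The rotation $e^{\theta J\Pi_a}$ multiplies $z_j^\sigma$ by $e^{-\ii\sigma\theta}$ for $j\in\cB_a$. It therefore commutes with every term that was put in $g$, which proves (iii).

\medskip\noindent\emph{Step 2: the positive frequencies.}
Put $\mathcal D\Phi:=d\Phi\,g$. We look for operators on $\cH_+$,
\[
T={\rm Id}+\sum_{k=1}^qT_k\,,\qquad Z=L+\sum_{k=1}^qZ_k\,,
\]
with $T_k(z)\in\cL(\cH_+,\cH)$, $\Pi_+T_k=0$ and $Z_k(z)\in\cL(\cH_+)$, such that $\mathcal DT-MT+TZ$ vanishes up to degree $q$. The equation of degree $k$ is
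\[
\mathcal D_0T_k-LT_k+T_kL+Z_k=G_k'\,.
\]
Here $G'_k$ is built from the terms of lower degree, from $g$, and from the Taylor coefficients of $W(K(z))$. By P.2 it has values in $\cL(\cH_+,\cH)$. We set $Z_k:=\Pi_+G_k'$ and obtain $T_k$ from Lemma \ref{hom2}. The equation also shows that $LT_k-T_kL$ has bounded coefficients of norm $\preceq1$.

\medskip\noindent\emph{Step 3: the projector.}
For real $z$ define
\[
{\bf T}:=dK\,\Pi+T\,\Pi_++\overline T\,\Pi_-\,,\qquad{\bf Z}:=dg\,\Pi+Z\,\Pi_++\overline Z\,\Pi_-\,.
\]
The polynomials ${\bf T}-{\rm Id}$ and $[L,{\bf T}]$ vanish at $z=0$ and have norm $\preceq1$. Choose $\varrho=N^{-C}$ with $C$ so large that, as polynomials in $z/\varrho$, the maps
\[
K\,,\qquad\varrho^{-1}(\Pi K-z)\,,\qquad{\bf T}-{\rm Id}\,,\qquad[L,{\bf T}]
\]
have norm $O(N^{-1})$. Then (i) follows from the chain rule and (ii) from the inverse function theorem. Moreover $\bf T$ is invertible on $\cH$ and on $D(L)$, and ${\bf T}^{-1}$ is regular of order $0$.

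Differentiating \eqref{R} gives $\mathcal D(dK)-M\,dK+dK\,dg=-dR$. Together with Step 2 and its complex conjugate, this shows that
\[
{\bf E}:=\mathcal D{\bf T}-M{\bf T}+{\bf T}{\bf Z}
\]
is bounded and regular of order $q$. We define $P:={\bf T}\Pi_+{\bf T}^{-1}$. Since $dK={\bf T}|_E$, one has $P\,dK=0$. Since $\bf Z$ commutes with $\Pi_+$,
\[
\mathcal DP-[M,P]=({\bf E}\Pi_+-P{\bf E})\,{\bf T}^{-1}\,.
\]
This proves (iv).\qed

\section{Dynamics and proof of the main result}

We may assume $n\ge n_0$, and we consider positive times, the other case being identical. Set
\begin{equation}\label{param}
\bn:=n+\ell\,,\qquad b:=r(\bn+1)+3\,,\qquad q:=3b\,.
\end{equation}
Only finitely many exponents of $N$ occur in the proof, and none depends on $s$. So we can fix $\delta>0$, independent of $s$, such that for $N\simeq\eps^{-\delta}$
\begin{equation}\label{delta}
\varrho\gtrsim\eps^{1/8}\,,\qquad\text{and}\qquad x\preceq y\ \Longrightarrow\ x\lesssim\eps^{-1/8}y
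\end{equation}
in each of the estimates below. We choose $a_*$ accordingly, and then take
\begin{equation}\label{s}
s\ge s_{r,n}:=\bn+\ell+\lceil2b/\delta\rceil\,.
\end{equation}
From now on $\eps$ is small, depending on $s$.

Let $U\in\cC^s$ be a solution satisfying
\begin{equation}\label{B1}
|U|_\bn\le\eps^{3/4}\,.
\end{equation}
We decompose it by setting
\[
z:=(\Pi K)^{-1}(\Pi U)\,,\qquad V:=U-K(z)\,,\qquad\zeta:=\dot z-g(z)\,.
\]
Then $\Pi V=0$, and $\|\pa_t^kz\|\lesssim\eps^{3/4}$ for $k\le\bn$ by Theorem \ref{NFT}(ii). Thus Remark \ref{curves} applies with $\eta=\eps^{3/4}$. Note that $\eta^q\le\eps^{2b}$. From \eqref{eq} and \eqref{R} we get
\begin{equation}\label{V}
\dot V=LV+S-dK(z)\zeta\,,\qquad S:=F(U)-F(K(z))+R(z)\,.
\end{equation}
Applying $\Pi$ to this equation gives
\begin{equation}\label{zeta}
\zeta=(\Pi dK(z))^{-1}\Pi S\,.
\end{equation}
We also put $\mu_k(t):=\max_{l\le k}\|\pa_t^lV(t)\|$ and $\mu_{-1}:=0$.

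The argument consists of four lemmas. The first reduces the estimate of $V$ to estimates in $\cH$.

\begin{lemma}\label{ell}
At any time at which \eqref{B1} holds,
\[
|V|_\bn+\sum_{k\le\bn}\|\pa_t^k\zeta\|\preceq\mu_\bn+\eps^{2b}\,.
\]
\end{lemma}
\begin{proof}
One has $|K(z)|_\bn\preceq\eps^{3/4}$ and $|R(z)|_\bn\preceq\eps^{2b}$. Hence, by \eqref{A1} and \eqref{zeta},
\[
|S|_\bn+\sum_{k\le\bn}\|\pa_t^k\zeta\|+|dK(z)\zeta|_\bn\preceq\eps^{3/4}|V|_\bn+\eps^{2b}\,.
\]
Lemma \ref{Aell}, applied to \eqref{V}, gives $|V|_\bn\preceq\mu_\bn+\eps^{3/4}|V|_\bn+\eps^{2b}$. The middle term is absorbed thanks to \eqref{delta}.
\end{proof}

Next we show that compatible data are very close to the manifold. This is the only place where the size of the derivatives of order larger than $\bn$ is used.

\begin{lemma}\label{init}
One has $\mu_\bn(0)\preceq\eps^{2b}$.
\end{lemma}
\begin{proof}
By Lemma \ref{Aloc} the solution exists on $[-1,1]$, with $|U|_s\lesssim\eps$. We work at $t=0$. The time derivatives of $z$ up to order $s-\ell$ are $O(\eps)$. By Remark \ref{curves}, those of $K(z)$ and $V$ are $\preceq\eps^{3/4}$ in $X$. In particular $\mu_{s-\ell}\le1$.

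Write
\[
S=\widetilde WV+R(z)\,,\qquad\widetilde W:=\int_0^1W(K(z)+\theta V)\,d\theta\,.
\]
Since $W(0)=0$, the time derivatives of $\widetilde W$ up to order $s-\ell$ are $\preceq\eps^{3/4}$ in $\cL(\cH)$. Using \eqref{zeta}, we obtain for $l\le k<s-\ell$
\[
\|\pa_t^l(S-dK(z)\zeta)\|\preceq\eps^{3/4}\mu_k+\eps^{2b}\,.
\]
As $\Pi V=0$, one has $N\|\pa_t^lV\|\lesssim\|L\pa_t^lV\|$. So \eqref{V} and \eqref{delta} give
\[
\mu_k\lesssim N^{-1}\mu_{k+1}+N^C\eps^{2b}\,,
\]
with $C$ independent of $k$ and $s$. Iterating from $k=\bn$ to $k=s-\ell-1$, we find $\mu_\bn\lesssim N^{-(s-\ell-\bn)}+N^C\eps^{2b}$. We conclude by \eqref{s}.
\end{proof}

In the next two lemmas we assume that on $[0,t_*]$, with $t_*\le\eps^{-r}$, one has \eqref{B1} and
\begin{equation}\label{B2}
|V|_\bn\le\eps^b\,.
\end{equation}
By Lemma \ref{ell}, this implies $\|\pa_t^k\zeta\|\preceq\eps^b$ for $k\le\bn$.

\begin{lemma}{\bf (High modes).}\label{high}
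On $[0,t_*]$ one has $|V|_\bn\le\eps^{b+1}$.
\end{lemma}
\begin{proof}
By \eqref{A2} and \eqref{B2},
\[
S=W(K(z))V+Q\,,\qquad|Q|_\bn\preceq\eps^{2b}\,.
\]
Then \eqref{zeta} gives $\|\pa_t^l\zeta\|\preceq\mu_l+\eps^{2b}$ for $l\le\bn$. Let $k\le\bn$ and $Y:=\pa_t^kV$. Since $s>\bn$, the curve $Y$ is $C^1$ in $\cH$ and has values in $D(L)$. Differentiating \eqref{V}, we obtain
\begin{equation}\label{Y}
\dot Y=M(z)Y-dK(z)\pa_t^k\zeta+h\,,\qquad\|h\|\preceq\mu_{k-1}+\eps^{2b}\,.
\end{equation}

Put $Y^+:=P(z)Y$. The second term in \eqref{Y} is annihilated by $P(z)$. So, by \eqref{cR},
\[
\dot Y^+=M(z)Y^++\big(\cR(z)+dP(z)\zeta\big)Y+P(z)h\,,
\]
and $\|\cR(z)+dP(z)\zeta\|\preceq\eps^b$. Consider the real quantity
\[
\mathcal N:=\langle\ii JY^+,Y^+\rangle\,.
\]
One has $\ii J={\rm Id}$ on $\cH_+$ and $\|P(z)-\Pi_+\|\preceq\eps^{3/4}$. Moreover $Y$ is real and $\Pi Y=0$, so that $\|\Pi_+Y\|^2=\frac12\|Y\|^2$. It follows that $\mathcal N\simeq\|Y\|^2$.

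By P.3 the operator $JM(z)$ is symmetric, so the term $M(z)Y^+$ does not contribute to $\dot{\mathcal N}$. Therefore
\[
|\dot{\mathcal N}|\preceq\eps^b\mathcal N+\|h\|\,\mathcal N^{1/2}\,.
\]
Since $b\ge r+3$, Gronwall's lemma and Lemma \ref{init} give
\[
\sup_{[0,t_*]}\mu_k\preceq\eps^{-r}\Big(\sup_{[0,t_*]}\mu_{k-1}+\eps^{2b}\Big)\,.
\]
By induction on $k$, $\mu_\bn\preceq\eps^{2b-r(\bn+1)}=\eps^{b+3}$. Lemma \ref{ell} and \eqref{delta} conclude the proof.
\end{proof}

\begin{lemma}{\bf (Low modes).}\label{lowmodes}
On $[0,t_*]$ one has $|U|_\bn\lesssim\eps$, and \eqref{actions} holds.
\end{lemma}
\begin{proof}
For $a\le a_*$ consider the loop $K_\theta:=K(e^{\theta J\Pi_a}z)$ and its action
\[
\cJ_a(z):=\frac1{4\pi}\int_0^{2\pi}\langle JK_\theta,\pa_\theta K_\theta\rangle\,d\theta\,.
\]
This is a polynomial of norm $\preceq1$, and
\begin{equation}\label{Ja}
\big|\cJ_a(z)-\tfrac12\|\Pi_az\|^2\big|\preceq\|z\|^3\,.
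\end{equation}
Since $g$ commutes with the rotation, the derivative of $K_\theta$ along $g$ is $dK\,g$ evaluated at $e^{\theta J\Pi_a}z$. An integration by parts and \eqref{R} then give
\[
d\cJ_a(z)g(z)=\frac1{2\pi}\int_0^{2\pi}\Big\langle J\big(LK_\theta+F(K_\theta)-R(e^{\theta J\Pi_a}z)\big),\pa_\theta K_\theta\Big\rangle\,d\theta\,.
\]
By P.3 the one-form $\langle J(LU+F(U)),\cdot\rangle$ is closed on the convex set $B\cap\cY$, so its integral along the loop vanishes. Only the term containing $R$ remains. Adding the contribution of $\zeta$, we get $|\frac d{dt}\cJ_a(z)|\preceq\eps^b$, and thus
\begin{equation}\label{drift}
|\cJ_a(z(t))-\cJ_a(z(0))|\preceq\eps^3\,.
\end{equation}
We multiply by $2^{2\beta a\bn}\preceq1$ and sum over $a\le a_*$. By F.1, \eqref{Ja} and \eqref{delta},
\begin{equation}\label{Lz}
\|L^\bn z(t)\|^2\lesssim\|L^\bn z(0)\|^2+\eps^{17/8}\,.
\end{equation}

It remains to compare $\|L^\bn z\|$ with $|U|_\bn$. Differentiating the equation $\dot z=Lz+(g(z)-Lz)+\zeta$, and using Remark \ref{curves}, we find for $k\le\bn$
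\[
\|\pa_t^kz-L^kz\|+\|\pa_t^kK(z)-L^kz\|_X\preceq\eps^{3/2}\,.
\]
By Hypothesis \ref{H1}, $\|L^kz\|_{X_i}\lesssim\|L^\bn z\|$ for $k+i\le\bn$. Together with \eqref{B2}, this gives
\[
|U|_\bn\lesssim\|L^\bn z\|+\eps^{5/4}\,,\qquad\|L^\bn z\|\lesssim|U|_\bn+\eps^{5/4}\,.
\]
Since $|U|_\bn(0)\lesssim\eps$, \eqref{Lz} implies $|U|_\bn(t)\lesssim\eps$.

In particular $\|z\|\lesssim\eps$, and so $\|U-z\|\preceq\eps^2$. Hence $\|({\rm Id}-\Pi)U\|^2\preceq\eps^4$ and, for $a\le a_*$, $\big|\|\Pi_aU\|^2-2\cJ_a(z)\big|\preceq\eps^3$. Now \eqref{actions} follows from \eqref{drift} and \eqref{delta}.
\end{proof}

\begin{proof}[{\bf Conclusion of the proof of Theorem \ref{main}}]
By Lemmas \ref{Aloc}, \ref{init} and \ref{ell}, the solution exists near $t=0$, and \eqref{B1}, \eqref{B2} hold strictly there. Let $t_*\le\eps^{-r}$ be the supremum of the times up to which $U$ exists in $\cC^s$ and satisfies both inequalities. By Lemmas \ref{high} and \ref{lowmodes},
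\[
|U|_\bn\lesssim\eps\,,\qquad|V|_\bn\le\eps^{b+1}\qquad\text{on }[0,t_*)\,.
\]
For $t<t_*$ the datum $U(t)$ is compatible of order $n_0$, and its size is $O(\eps)$ because $n_0\le\bn-\ell$. By Lemma \ref{Aloc}(i) the solution extends to $[0,t+1]$, and by Lemma \ref{Aloc}(ii) it stays in $\cC^s$. By continuity, \eqref{B1} and \eqref{B2} hold beyond $t_*$, so $t_*=\eps^{-r}$. Finally \eqref{bound} follows from $|U|_\bn\lesssim\eps$, since $n=\bn-\ell$.
\end{proof}

\section{Applications}

In all the examples Hypothesis \ref{H3} comes from the following lemma. Results of this kind are in \cite{DS,BFLM,BBGI}. We include a proof to show that only an upper bound on the counting function is needed.

\begin{lemma}\label{nonres}
Let $0\le\lambda_1\le\lambda_2\le\dots$ satisfy $\#\{j:\lambda_j\le x\}\lesssim x^\kappa$ for $x\ge1$. Assume either that $\omega_j=\sqrt{\lambda_j+m}$, or that $\lambda_1>0$ and $\omega_j=\sqrt{\lambda_j(\lambda_j+m)}$. Then Hypothesis \ref{H3} holds for almost every $m>0$.
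\end{lemma}
\begin{proof}
By the pigeonhole principle there are $t_a\in(2^a,2^{a+1})$ at distance $\gtrsim2^{-\kappa a}$ from all the $\lambda_j$. Put
\[
\cB_0:=\{j:\lambda_j<t_0\}\,,\qquad\cB_a:=\{j:t_{a-1}<\lambda_j<t_a\}\,.
\]
Then F.1 holds, with $\beta=1/2$ or $\beta=1$.

Let $m$ vary in a compact interval of $(0,\infty)$, and fix an unbalanced multi-index of length $q$. Set
\[
h(m):=\sum_i\sigma_i\omega_{j_i}\,,\qquad\rho:=2+\max_i\lambda_{j_i}\,,\qquad x_i:=(\lambda_{j_i}+m)^{-1}\,.
\]
For $k\ge0$ one has
\begin{equation}\label{der}
h^{(k+1)}(m)=c_k\sum_i\sigma_i\,\vartheta(x_i)\,x_i^k\,,\qquad c_k\ne0\,,
\end{equation}
where $\vartheta(x)=x^{1/2}$ in the first case and $\vartheta(x)=(1-mx)^{1/2}$ in the second. In particular these derivatives are bounded.

There is $a$ such that $\sum_{\lambda_{j_i}<t_a}\sigma_i\ne0$. If some $\lambda_{j_i}$ exceeds $t_a$, then $t_a\le\rho$, and the points $x_i$ coming from the two sides of $t_a$ are at distance $\gtrsim\rho^{-C}$. In any case there is a smooth function $\chi$, with derivatives of order at most $q$ of size $O(\rho^C)$, such that
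\[
\chi(x_i)=1/\vartheta(x_i)\quad\text{if }\lambda_{j_i}<t_a\,,\qquad\chi(x_i)=0\quad\text{otherwise.}
\]
Divided differences are bounded by derivatives. So, by Newton's formula, the polynomial of degree less than $q$ interpolating $\chi$ at the $x_i$ has coefficients $O(\rho^C)$. Combining the identities \eqref{der} with these coefficients, we get for every $m$
\[
1\le\Big|\sum_{\lambda_{j_i}<t_a}\sigma_i\Big|\lesssim\rho^C\max_{1\le k\le q}|h^{(k)}(m)|\,.
\]

Hence the interval splits into $O(\rho^C)$ subintervals, on each of which one derivative of order between $1$ and $q$ has modulus $\gtrsim\rho^{-C}$. We recall the sublevel estimate (see \cite{CCW}): if $|h^{(k)}|\ge c$ on an interval, the subset where $|h|\le\eta$ has measure at most $C_k(\eta/c)^{1/k}$. It gives
\[
{\rm meas}\{m:|h(m)|\le\rho^{-\tau}\}\lesssim\rho^{C'-\tau/q}\,.
\]
There are $O(x^{\kappa q})$ multi-indexes with $\rho\le x$, so these measures are summable if $\tau$ is large. By the Borel--Cantelli lemma, for almost every $m$ one has $|h(m)|>\rho^{-\tau}$ with finitely many exceptions. Each $h$ is analytic and not constant, so for almost every $m$ no $h$ vanishes. This proves F.2.
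\end{proof}

\subsection{Klein--Gordon equation}\label{KGsec}

Consider
\begin{equation}\label{KG}
u_{tt}-\Delta u+mu=f(x,u)\,,\qquad x\in\Omega\,,\qquad(u,u_t)|_{t=0}=(u_0,u_1)\,,
\end{equation}
where $f\in C^\infty(\R^d\times\R;\R)$ and $f(x,0)=\pa_uf(x,0)=0$. We assume one of the following:
\begin{itemize}
\item $\Omega\subset\R^d$ is any bounded open set, with Dirichlet conditions;
\item $\Omega\subset\R^d$ is a bounded Lipschitz domain, with Neumann conditions.
\end{itemize}
Let $A$ be the corresponding realization of $-\Delta$, defined by its quadratic form.

\begin{theorem}\label{KGthm}
There is a set of masses $m>0$ of full measure, depending only on $A$, for which the following holds. Given $r,n\ge1$, there are $s,\eps_0,C>0$ such that, if
\[
u_0,u_1\in C_c^\infty(\Omega)\,,\qquad\|u_0\|_{C^s}+\|u_1\|_{C^s}\le\eps\le\eps_0\,,
\]
then \eqref{KG} has a solution $u\in C^\infty([-\eps^{-r},\eps^{-r}];D(A)\cap L^\infty)$, and
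\[
\sum_{k\le n}\|\pa_t^ku(t)\|_{L^\infty}\le C\eps\,,\qquad|t|\le\eps^{-r}\,.
\]
\end{theorem}

If the boundary is smooth one can control Sobolev norms and allow general data. For $(u_0,u_1)\in H^{s+1}\times H^s$ with $s$ large, let $u_k\in H^{s+1-k}$ be the $k$-th time derivative at $t=0$, computed from the equation. The usual Dirichlet compatibility conditions are $u_k|_{\pa\Omega}=0$ for $k\le s$.

\begin{theorem}\label{KGsmooth}
Let $\overline\Omega$ be a compact Riemannian manifold with smooth boundary. Consider \eqref{KG} with Dirichlet conditions and with $f\in C^\infty(\overline\Omega\times\R;\R)$ vanishing to second order at $u=0$. For almost every $m>0$ and all $r,n\ge1$ there are $s,\eps_0,C>0$ with the following property. If the data satisfy the compatibility conditions and $\|u_0\|_{H^{s+1}}+\|u_1\|_{H^s}\le\eps\le\eps_0$, then the solution exists for $|t|\le\eps^{-r}$, and for these times
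\[
\|u(t)\|_{H^{n+1}}+\|u_t(t)\|_{H^n}\le C\eps\,.
\]
\end{theorem}

To prove the two theorems, put $\Lambda:=(A+m)^{1/2}$ and $D^\sigma:=D(\Lambda^\sigma)$, and let $D^{-\sigma}$ be the dual of $D^\sigma$. We take
\begin{equation}\label{setting}
\cH:=D^{1/2}\times D^{-1/2}\,,\quad L(u,v):=(v,-\Lambda^2u)\,,\quad F(u,v):=(0,f(x,u))\,.
\end{equation}
Then $\omega_j=\sqrt{\lambda_j+m}$, where the $\lambda_j$ are the eigenvalues of $A$, and
\[
\langle JU,U'\rangle=\int(vu'-uv')\,,\qquad L^{-1}(u,v)=(-\Lambda^{-2}v,u)\,.
\]
Moreover $W(U)(u',v')=(0,\pa_uf(x,u)u')$, which gives P.3.

\begin{proof}[Proof of Theorem \ref{KGthm}]
The semigroup $e^{-tA}$ is a contraction on all the spaces $L^p$, and
\[
\|e^{-tA}\|_{L^p\to L^{p'}}\lesssim1+t^{-\frac d2(\frac1p-\frac1{p'})}\,,\qquad p\le p'\,.
\]
For Dirichlet conditions this follows from domination by the heat kernel of $\R^d$, and for Neumann conditions from the extension property of Lipschitz domains \cite[Chapter 2]{Dav}. In particular ${\rm Tr}\,e^{-tA}\lesssim t^{-d/2}$ for $t\le1$. So $\#\{\lambda_j\le x\}\lesssim x^{d/2}$, and Lemma \ref{nonres} applies.

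Define $p_i$ by $1/p_i=(d-i)/(2d)$, $0\le i\le d$, so that $p_0=2$ and $p_d=\infty$. From $\Lambda^{-2}=\int_0^\infty e^{-mt}e^{-tA}dt$ we see that
\begin{equation}\label{Lp}
(A+m)^{-1}:L^{p_i}\to L^{p_{i+1}}\quad\text{is bounded.}
\end{equation}
Set $Z_i:=D^{1/2}\cap L^{p_i}$ and
\[
X_{2i+1}:=Z_i\times L^{p_i}\quad(0\le i\le d)\,,\qquad X_{2i}:=Z_i\times L^{p_{i-1}}\quad(1\le i\le d)\,.
\]
By \eqref{Lp}, Hypothesis \ref{H1} holds with $\ell=2d+1$ and $X=(D^{1/2}\cap L^\infty)\times L^\infty$. The map $u\mapsto f(x,u)$ is smooth on $L^\infty$, and multiplication by a bounded function acts on every $L^p$. This gives P.1 and P.2.

Since $f(x,0)=0$, the recursion of Definition \ref{comp} preserves $C_c^\infty(\Omega)^2\subset D(L)$. So the data are compatible of every order $s'$, and their size is $O(\eps)$ if $s\ge s'+1$. We apply Theorem \ref{main}, with $r+1$ in place of $r$ to absorb constants. Smoothness in time follows from Lemma \ref{Aloc}(ii).
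\end{proof}

\begin{proof}[Proof of Theorem \ref{KGsmooth}]
We keep \eqref{setting}. Fix $\ell>\max(n,d/2)$ and set
\[
X_i:=(H^i\cap H_0^1)\times H^{i-1}\,,\qquad1\le i\le\ell\,.
\]
Hypothesis \ref{H1} is elliptic regularity for the Dirichlet problem. The map $u\mapsto f(x,u)$ is smooth on $H^\ell$, and the elements of $H^\ell$ are multipliers of $H^i$ for $0\le i\le\ell$. This gives P.1 and P.2. Hypothesis \ref{H3} follows from Weyl's law and Lemma \ref{nonres}. The vectors $U_k=(u_k,u_{k+1})$ show that the datum is compatible of order $s-\ell$, with size $O(\eps)$. Theorem \ref{main} then applies.
\end{proof}

\begin{remark}
By scaling, one can also fix $m>0$ and obtain both theorems for almost every dilation of the given domain.
\end{remark}

\subsection{Clamped plates}

Let $\Omega\subset\R^d$ be bounded, with smooth boundary. Let $G(x,u,\xi)$ be a smooth real function vanishing to third order at $(u,\xi)=0$. We consider the equation
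\begin{equation}\label{plate}
u_{tt}+\Delta^2u+mu=-\pa_uG(x,u,\nabla u)+{\rm div}\,\pa_\xi G(x,u,\nabla u)\,,
\end{equation}
with $u=\p a_\nu u=0$ on $\pa\Omega$. Its periodic version is treated in \cite{BFM}.

\begin{theorem}
For almost every $m>0$ and all $r,n\ge1$ there are $s,\eps_0,C>0$ with the following property. If $u_0,u_1\in C_c^\infty(\Omega)$ and $\|u_0\|_{H^s}+\|u_1\|_{H^s}\le\eps\le\eps_0$, then the solution of \eqref{plate} exists for $|t|\le\eps^{-r}$, and for these times
\[
\|u(t)\|_{H^{n+2}}+\|u_t(t)\|_{H^n}\le C\eps\,.
\]
\end{theorem}
\begin{proof}
We use \eqref{setting}, where now $A$ is the clamped bilaplacian and $f$ is replaced by the right hand side of \eqref{plate}. One has $D^1=H_0^2$ and, by interpolation \cite{LM}, $D^{1/2}=H_0^1$. Fix $\ell>\max(n,d)$ and set
\[
X_i:=(H^{2i+1}\cap H_0^1)\times H^{2i-1}\,,\qquad0\le i\le\ell\,.
\]
By elliptic regularity \cite{LM}, $\Lambda^{-2}$ maps $H^{2i-1}$ to $H^{2i+3}\cap H_0^2$. This is Hypothesis \ref{H1}.

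The linearization of the nonlinearity is a formally symmetric second order operator in divergence form. Its coefficients belong to $H^{2\ell}$ and depend smoothly on $u\in H^{2\ell+1}$. It therefore maps $H^{2i+1}\cap H_0^1$ to $H^{2i-1}$ for $0\le i\le\ell$, which gives Hypothesis \ref{H2}. Lemma \ref{nonres} applies by Weyl's law, and compactly supported data are compatible as before. The result follows from Theorem \ref{main}.
\end{proof}

\subsection{Stability of the ground state in NLS}

Let $\Omega\subset\R^d$ be a bounded connected Lipschitz domain, with the measure normalized to have total mass one. For an integer $k\ge1$ consider
\begin{equation}\label{NLS}
\ii\psi_t=-\Delta\psi+|\psi|^{2k}\psi
\end{equation}
with Neumann conditions. For each $p>0$ it has the solution $\sqrt p\,e^{-\ii p^kt}$. Let $\mathcal A:=\C+C_c^\infty(\Omega)$.

\begin{theorem}
For almost every $p>0$ and every $r\ge1$ there are $s,\eps_0,C>0$ with the following property. If $\psi_0\in\mathcal A$ satisfies $\|\psi_0\|_{L^2}^2=p$ and $\|\psi_0-\sqrt p\|_{C^s}\le\eps\le\eps_0$, then the solution of \eqref{NLS} exists for $|t|\le\eps^{-r}$, and for these times
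\[
\inf_{\theta\in\R}\|\psi(t)-\sqrt p\,e^{\ii\theta}\|_{L^\infty}\le C\eps\,.
\]
\end{theorem}
\begin{proof}
We eliminate the zero mode as in \cite{FGL}. Write
\[
\psi=e^{\ii\theta}(\alpha+w)\,,\qquad\int w=0\,,\qquad\alpha:=(p-\|w\|_{L^2}^2)^{1/2}\,,
\]
and put $\mathcal G:=|\alpha+w|^{2k}(\alpha+w)$. Then \eqref{NLS} is equivalent to the equation $\dot\theta=-\alpha^{-1}{\rm Re}\int\mathcal G$ together with
\begin{equation}\label{red}
\ii\dot w=Aw+\mathcal G-\int\mathcal G-\frac w\alpha\,{\rm Re}\int\mathcal G\,.
\end{equation}
Here $A$ is the Neumann Laplacian on functions with zero average, which is strictly positive. Equation \eqref{red} is Hamiltonian, with Hamiltonian $\int|\nabla w|^2+\frac1{k+1}|\alpha+w|^{2k+2}$. In the real variables $w=w_1+\ii w_2$ its linear part is
\[
L(w_1,w_2)=(Aw_2,-(A+m)w_1)\,,\qquad m:=2kp^k\,.
\]

Let $\cH$ be the space of pairs in $L^2$ with zero average, with the equivalent squared norm $\int(w_1Dw_1+w_2D^{-1}w_2)$, where $D:=(1+mA^{-1})^{1/2}$. Then $L$ is skew-adjoint, and $\langle JU,U'\rangle=\int(w_2w_1'-w_1w_2')$, so P.3 holds. The frequencies are $\omega_j=\sqrt{\lambda_j(\lambda_j+m)}$. By Lemma \ref{nonres}, Hypothesis \ref{H3} holds for almost every $p$.

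Take $X_i:=\cH\cap(L^{p_i})^2$, $0\le i\le d$, with $p_i$ as in Section \ref{KGsec}. Hypothesis \ref{H1} follows from \eqref{Lp} and from the identity
\[
A^{-1}=\sum_{l=1}^d(A+1)^{-l}+(A+1)^{-d}A^{-1}\,.
\]
On a small ball of $L^\infty$, the differential of the nonlinearity is the sum of a multiplication operator and of a finite rank operator. Both are given by bounded functions depending smoothly on $w$, so P.1 and P.2 hold.

Finally, $\mathcal A$ is an algebra, it is invariant under $\Delta$, and it lies in the domain of the Neumann Laplacian. So $w(0)$ is compatible of every order $s'$, with size $O(\eps)$ if $s\ge2s'$. Theorem \ref{main} gives $\|w(t)\|_{L^\infty}\lesssim\eps$ for $|t|\le\eps^{-r}$, which proves the result.
\end{proof}

\appendix

\section{Some technical lemmas}\label{app}

Here only Hypotheses \ref{H1} and \ref{H2} are used. The estimates involving $|\cdot|_n$ are pointwise in time.

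\begin{lemma}\label{Acomp}
Let $n\ge n_0$, and let $U,U'\in\cC^n(I)$ have values in $B$. Then $F(U)\in\cC^n(I)$. If $|U|_n,|U'|_n\le1$, then
\begin{align}
|F(U)-F(U')|_n&\lesssim(|U|_n+|U'|_n)\,|U-U'|_n\,,\label{A1}\\
|F(U)-F(U')-W(U')(U-U')|_n&\lesssim|U-U'|_n^2\,.\label{A2}
\end{align}
\end{lemma}
\begin{proof}
Suppose first that the curves are smooth with values in $X$. By P.2 and the symmetry of the differentials,
\begin{equation}\label{multi}
\|d^jF(U)(Y_1,\dots,Y_j)\|_{X_i}\lesssim_j\|Y_l\|_{X_i}\prod_{l'\ne l}\|Y_{l'}\|_X
\end{equation}
for any choice of $l$. Write the left hand sides of \eqref{A1} and \eqref{A2} by Taylor's formula, as integrals of $d^2F$, and differentiate at most $n-i$ times in $t$. In each term we measure in $X_i$ the argument carrying the most derivatives. The other arguments carry at most $n/2\le n-\ell$ derivatives, and we measure them in $X$. This proves both estimates.

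The general case follows by mollification in time. Indeed the mollified curves converge in $\cC^n$, and by \eqref{multi} so do their images under $F$.
\end{proof}

\begin{lemma}\label{Aell}
Let $n>\ell$. If $U\in C^n(I;\cH)$ solves $\dot U=LU+h$ with $h\in\cC^{n-1}(I)$, then $U\in\cC^n(I)$ and
\[
|U|_n\lesssim\sum_{k\le n}\|\pa_t^kU\|+|h|_{n-1}\,.
\]
\end{lemma}
\begin{proof}
Since $U=L^{-1}(\dot U-h)$, for $k\le n-i-1$ one has
\[
\|\pa_t^kU\|_{X_{i+1}}\lesssim\|\pa_t^{k+1}U\|_{X_i}+\|\pa_t^kh\|_{X_i}\,.
\]
The claim follows by induction on $i$.
\end{proof}

\begin{lemma}\label{Aloc}
Let $n\ge n_0$, and let $U_0$ be compatible of order $n$.
\begin{itemize}
\item[(i)] If $\|U_0\|_{(n)}$ is small enough, then \eqref{eq} has a solution in $\cC^n([-1,1])$, with $|U|_n\lesssim\|U_0\|_{(n)}$.
\item[(ii)] Let $I$ be an interval containing $0$. Solutions in $\cC^{n_0}(I)$ with values in $B$ are unique, and they belong to $\cC^n(I)$.
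\end{itemize}
\end{lemma}
\begin{proof}
We use a standard fact \cite[Chapters 4 and 6]{Paz}. If $\mathcal W\in C^1(I;\cL(\cH))$, $h\in C^1(I;\cH)$ and $Y(0)\in D(L)$, then the mild solution of $\dot Y=LY+\mathcal WY+h$ is a $C^1$ solution, and $\dot Y$ is the mild solution of the differentiated equation.

(i) Put $\eps:=\|U_0\|_{(n)}$. Consider the set of $U\in\cC^n([-1,1])$ such that
\[
\sup|U|_n\le C_0\eps\,,\qquad\pa_t^kU(0)=U_k\quad\text{for }k\le n\,.
\]
It is closed, and for $C_0$ large it contains the polynomial $\sum_{k\le n}U_kt^k/k!$. Given $U$ in this set, let $\tilde U$ solve $\pa_t\tilde U=L\tilde U+F(U)$ with $\tilde U(0)=U_0$. By compatibility and the above fact, applied $n$ times, $\tilde U\in C^n([-1,1];\cH)$ and
\[
\pa_t^k\tilde U(t)=e^{tL}U_k+\int_0^te^{(t-t')L}\pa_t^kF(U)(t')\,dt'\,,\qquad k\le n\,.
\]
By Lemmas \ref{Acomp} and \ref{Aell}, $\sup|\tilde U|_n\lesssim\eps+(C_0\eps)^2$, and the map $U\mapsto\tilde U$ has Lipschitz constant $O(C_0\eps)$. For $C_0$ large and $\eps$ small it is a contraction of the set into itself.

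(ii) Uniqueness follows from Gronwall's lemma, since $\|F(U)-F(U')\|\lesssim\|U-U'\|$ on $B$ by P.2. Suppose now that $U\in\cC^k(I)$ with $n_0\le k<n$. Then $Y:=\pa_t^kU$ is the mild solution of
\[
\dot Y=LY+W(U)Y+h\,,\qquad Y(0)=U_k\in D(L)\,.
\]
Here $h$ is a sum of terms $d^jF(U)(\pa_t^{k_1}U,\dots,\pa_t^{k_j}U)$ with $j\ge2$, $k_l\ge1$ and $\sum k_l=k$. In each term the largest $k_l$ is at most $k-1$, and the others are at most $k/2\le k-\ell-1$. By \eqref{multi}, $h\in C^1(I;\cH)$. Hence $U\in C^{k+1}(I;\cH)$. Since $F(U)\in\cC^k(I)$, Lemma \ref{Aell} gives $U\in\cC^{k+1}(I)$, and we conclude by induction on $k$.
\end{proof}

\end{document}
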